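\documentclass[12pt,reqno]{amsart}

\usepackage{amsfonts,amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}{\bf{Remark}}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\al}{\alpha}
\newcommand{\gam}{\gamma}
\newcommand{\ep}{\varepsilon}
\newcommand{\lam}{\lambda}
\newcommand{\kap}{\kappa}
\newcommand{\Del}{\Delta}
\newcommand{\Om}{\Omega}
\newcommand{\bm}{\overline{m}}
\newcommand{\Div}{{\rm div}\,}

\begin{document}
\title[A planar hyperbolic-parabolic chemotaxis system]
{Global existence for a planar hyperbolic-parabolic chemotaxis system
with large data}
\author{Claude}
\date{Autonomous unpublished manuscript}

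\begin{abstract}
We study the Keller--Segel model with logarithmic sensitivity in which the
signal is consumed and does not diffuse. This model is equivalent to a
hyperbolic-parabolic system of conservation laws. In two space dimensions we
prove that it has a unique global classical solution for data of any size,
and for a consumption rate given by any positive power of the density.
The result holds on the plane, on the torus and on bounded domains. In the
last two cases the solution of the chemotaxis model also relaxes
exponentially. The proof adapts a family of a-priori estimates from
mean field games with congestion.
\end{abstract}

\maketitle

\section{Introduction}

Models of cells that follow and consume a non-diffusing signal go back to
Keller and Segel \cite{KS}. They reappear in the theory of reinforced random
walks \cite{OS,LS} and of tumor angiogenesis \cite{LSN}. For the logarithmic
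sensitivity, large solutions are well understood in one space dimension. In
two dimensions, it has been an open problem whether large smooth data give
global smooth solutions. Here we show that they do.

Let $m$ be the density of the cells and $\varphi>0$ the concentration of the
signal. The model is
\begin{equation}\label{model}
m_t-\Del m+\chi\,\Div\Big(m\frac{D\varphi}{\varphi}\Big)=0,
\qquad \varphi_t=-\mu\, m^{\al}\varphi ,
\end{equation}
with constants $\chi,\mu,\al>0$. The standard case is $\al=1$. We set
$u=-\chi\log\varphi$ and multiply $m$ by $(\chi\mu)^{1/\al}$. If we also
allow a given vector field $b=b(x)$, which is zero in \eqref{model}, we
arrive at
\begin{align}
&u_t=m^{\al} &&\text{in }\Om\times(0,\infty),\label{eq-1}\\
&m_t-\Del m-\Div(mDu)-\Div(mb)=0 &&\text{in }\Om\times(0,\infty).\label{eq-2}
\end{align}
In terms of $q:=Du+b$, these equations form the system
\begin{equation}\label{conslaw}
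m_t-\Div(mq)=\Del m,\qquad q_t-D(m^\al)=0 .
\end{equation}
The field $b$ lets us treat data $q(\cdot,0)$ that are not gradients. We
prescribe $(u,m)=(u_0,m_0)$ at $t=0$. When $\Om$ has a boundary, with outer
normal $\nu$, we impose the no-flux condition $(Dm+mq)\cdot\nu=0$. When
$\Om=\R^2$, the density tends to a given constant $\bm$ at infinity.
Otherwise $\bm$ denotes the average $\langle m_0\rangle$ of $m_0$ over $\Om$.

By a \emph{classical solution} on $[0,T)$ we mean a solution of this problem
with the following properties for every $T'<T$. The functions $u,m$ belong to
$C^{2,1}(\overline\Om\times[0,T'])$, they are bounded together with the
corresponding derivatives, and $\inf m>0$ on this set. If $\Om=\R^2$, we also
require that $m-\bm$ and $u-\bm^\al t$ belong to $C([0,T'];H^1(\R^2))$.
Our main result is the following.

\begin{thm}\label{thm:main}
Suppose that
\begin{itemize}
\item[{\rm(A1)}] $\al>0${\rm;}
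\item[{\rm(A2)}] $\Om$ is $\R^2$, the torus $\T^2$, or a bounded domain in
$\R^2$ with smooth boundary{\rm;}
\item[{\rm(A3)}] $u_0,m_0,b$ are smooth on $\overline\Om$ and $\inf m_0>0$.
If $\Om$ has a boundary, then $b\cdot\nu=(Dm_0+m_0Du_0)\cdot\nu=0$ on
$\partial\Om$. If $\Om=\R^2$, then $\bm>0$ and $u_0$, $m_0-\bm$, $b$ belong
to $H^k(\R^2)$ for all $k$.
\end{itemize}
Then \eqref{eq-1}-\eqref{eq-2} has exactly one classical solution on
$[0,\infty)$. If $\Om\ne\R^2$, then $C^{-1}\le m\le C$ on
$\Om\times[0,\infty)$ for some $C>0$. If in addition $b=0$, there are
$C,\lam>0$ such that, for all $t\ge0$,
\begin{equation}\label{decay}
\|m(t)-\bm\|_{L^\infty(\Om)}
+\|u(t)-\langle u(t)\rangle\|_{L^\infty(\Om)}
+\|Du(t)\|_{L^2(\Om)}\le Ce^{-\lam t}.
\end{equation}
\end{thm}

No smallness, symmetry or convexity is assumed. In particular, the signal in
\eqref{model} cannot vanish in finite time. For $\al=1$, densities that
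vanish somewhere, or at infinity, are treated in Remark \ref{rem:vacuum}.

System \eqref{conslaw} with $\al=1$ has been studied by many authors. In one
dimension, global solutions for large data were obtained in \cite{GXZZ,LPZ};
see \cite{ZLMZ} for other powers. In several dimensions, local well-posedness
and blow-up criteria were proved in \cite{LLZ,FZ}. Global solutions close to
a constant state were constructed in \cite{LLZ,LPZ,Hao,WXY}. The closest
results to ours are those of Wang, Wang and Zhao \cite{WWZ} and of Peng, Wang
and Zhu \cite{PWZ}. They allow large oscillations, but they still need a
small initial energy. To our knowledge, no global regularity theorem for
general large data was known for $\al=1$ in two dimensions. The exponent
$\al=2$ is special because \eqref{conslaw} is then symmetric, and it was
studied on the torus in \cite{GB}. When the signal diffuses, the theory is
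different and relies on the smoothing of $\varphi$; see the survey \cite{LW}
and, for constant sensitivity, the recent paper \cite{SWY}. No such smoothing
is available in \eqref{eq-1}. Moreover, the basic energy controls
$\int|Du|^2$ and $\int m^\al$, and in the plane both are invariant under the
scaling of the equations. The problem is therefore critical for every $\al$.

Our approach comes from the work of Gomes and Mitake \cite{GM} on stationary
mean field games with congestion. They multiply a Hamilton--Jacobi equation
and a Fokker--Planck equation by two different powers of the density. The
exponents are matched so that the terms containing $Du\cdot Dm$ cancel.
Sending the exponent to $-\infty$ gives a lower bound for $m$, from which
regularity and existence follow. We use the matched multipliers
\[
(p-1)\,m^{p}e^{(p-1)u}\quad\text{for \eqref{eq-1}},\qquad
p\,m^{p-1}e^{(p-1)u}\quad\text{for \eqref{eq-2}}.
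\]
The exponential factor turns the sum into a time derivative, and the mixed
terms become part of a perfect square. We then let $p\to+\infty$ and
$p\to-\infty$.

The resulting functional is a weighted $L^p$ norm of $me^{u}$. For $p>1$,
such norms are well known in the study of non-diffusing signals
\cite{FT,CPZ}. They are effective when the weight $e^{-u}$ stays between two
positive constants. For the logarithmic sensitivity, that bound is precisely
what has to be proved. The new ingredient is Lemma \ref{lem:key}, a Sobolev
inequality whose weight is the density itself. Its constant involves only the
energy and its dissipation, and not the oscillation of $u$.

Section \ref{sec:ape} contains the a-priori estimates. In Section
\ref{sec:exist} we construct a local solution and use these estimates to
continue it for all times. Uniqueness is proved in Appendix \ref{sec:unique}.

\section{A-priori Estimates}\label{sec:ape}

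Throughout this section, (A1)--(A3) hold and $(u,m)$ is a classical solution
on $[0,T)$ with $T<\infty$. The positive constants $c,C$ depend on $\al$,
$\Om$ and the data. They may also depend on $T$ if $\Om=\R^2$, but not
otherwise, unless we say so. We may argue on $[0,T']$ with $T'<T$, where all
the quantities below are finite, because the bounds will not depend on $T'$.
Integrals without limits are over $\Om$, and $\|\cdot\|_r$ is the norm of
$L^r(\Om)$. A \emph{cell} is a unit square of the integer lattice if
$\Om=\R^2$, and is $\Om$ itself otherwise.

Subtracting a function of $t$ from $u$ does not affect \eqref{eq-2}. In this
section we subtract $\bm^\al t$ if $\Om=\R^2$, and $\langle u(t)\rangle$
otherwise, and we still call the result $u$. Thus
\begin{equation}\label{eq:u}
u_t=m^\al-\kap,\qquad
\kap:=\begin{cases}\bm^\al&\text{if }\Om=\R^2,\\
\langle m^\al(t)\rangle&\text{otherwise.}\end{cases}
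\end{equation}
We set
\[
a:=e^{-u},\qquad w:=me^{u}.
\]
Then $m=aw$, and \eqref{eq-2} reads $m_t=\Div\big(a(Dw+wb)\big)$. The
boundary condition becomes $Dw\cdot\nu=0$. Consequently,
\begin{equation}\label{eq:w}
w_t=a^{-1}\Div(aDw)+R=\Del w-Du\cdot Dw+R,
\end{equation}
where
\[
R:=\Div(wb)-w\,b\cdot Du+(m^\al-\kap)w .
\]

We begin with the energy identity, which is well known (see, for example,
\cite{LLZ,LPZ} for $\al=1$). Define
\begin{gather*}
\Psi(s):=\al\int_{\bm}^{s}(s-\sigma)\sigma^{\al-2}\,d\sigma\ge0,\qquad
h:=m^{\al/2}-\bm^{\al/2},\\
E(t):=\int\Big(\Psi(m)+\frac12|Du+b|^2\Big)dx,\qquad
I(t):=\al\int m^{\al-2}|Dm|^2\,dx .
\end{gather*}

\begin{prop}\label{prop:energy}
We have $E(t)+\int_0^tI\,ds=E(0)$. Moreover, for all $t$,
\begin{equation}\label{basic}
\|h\|_2+\|u\|_{H^1}+\kap\le C,\qquad \|h\|_4^4\le C(1+I),
\end{equation}
and, for every cell $Q$ and every $\lam>0$,
\begin{equation}\label{cells}
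\int_Q m\,dx\le C,\qquad \int_Qe^{\lam|u|}\,dx\le C_\lam .
\end{equation}
\end{prop}
\begin{proof}
Since $\Psi''(m)=\al m^{\al-2}$, multiplying \eqref{eq-2} by $\Psi'(m)$ gives
\[
\frac{d}{dt}\int\Psi(m)\,dx=-I-\int D(m^\al)\cdot q\,dx
=-I-\int q_t\cdot q\,dx .
\]
This is the identity. For $s\ge2\bm$ we have $\Psi(s)\ge c(s+s^\al)$, as one
sees by restricting the integral to $[\bm,3\bm/2]$ or to $[s/2,3s/4]$. Also
$\Psi''(\bm)>0$ and $\Psi(0+)=\bm^\al>0$. Hence $m\le 2\bm+C\Psi(m)$ and
$h^2\le C\Psi(m)$. This bounds $\int_Qm$, $\|h\|_2$ and $\kap$. Since
$\|Dh\|_2^2=\al I/4$, the estimate for $\|h\|_4$ follows from
Ladyzhenskaya's inequality
\begin{equation}\label{lady}
\|g\|_4^2\le C\|g\|_2\|g\|_{H^1}.
\end{equation}

The energy also bounds $\|Du\|_2$. If $\Om\ne\R^2$, then $\|u\|_2\le C$ by
Poincar\'e's inequality. If $\Om=\R^2$, then $u_t=h^2+2\bm^{\al/2}h$, so
$\|u_t\|_2\le C(1+I)^{1/2}$ and again $\|u\|_2\le C$. Finally, Trudinger's
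inequality \cite{Tr1} states that $\int_Q\exp(\beta g^2)\,dx\le C$ whenever
$\|g\|_{H^1(Q)}\le1$, where $\beta,C>0$ depend only on the shape of $Q$. This
gives the second bound in \eqref{cells}.
\end{proof}

We now introduce the matched powers. If $\Om=\R^2$, let
$\eta(x):=e^{-|x-y|}$, where $y\in\R^2$ is a parameter. Otherwise let
$\eta:=1$. In both cases $|D\eta|\le\eta$. For $p\ne0$, put
\[
G_p(t):=\int\eta^2aw^p\,dx,\qquad
\cD_p(t):=\int\eta^2a\,|Dw^{p/2}|^2\,dx,\qquad
N_p:=\sup_{t,\,y}G_p(t).
\]
For any $g\ge0$, both $\sup_y\int\eta g$ and $\sup_y\int\eta^2g$ are
comparable to $\sup_Q\int_Qg$. In particular, $N_1\le C$ by \eqref{cells}.

\begin{prop}\label{prop:magic}
Let $p\ge2$ or $p<0$. Then, with $C$ independent of $p$ and $y$,
\begin{equation}\label{magic}
G_p'+\frac{2(p-1)}{p}\,\cD_p
\le(p-1)\int(m^\al-\kap)\eta^2aw^p\,dx+C(1+p^2)G_p .
\end{equation}
\end{prop}
\begin{proof}
Multiply \eqref{eq:u} by $(p-1)\eta^2m^pe^{(p-1)u}$ and \eqref{eq-2} by
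$p\,\eta^2m^{p-1}e^{(p-1)u}$, add, and integrate. Since
$m^pe^{(p-1)u}=aw^p$, we obtain
\[
G_p'=(p-1)\int(m^\al-\kap)\eta^2aw^p\,dx
-p\int D(\eta^2w^{p-1})\cdot a(Dw+wb)\,dx .
\]
The last term, including its sign, equals
\begin{multline*}
-p(p-1)\int\eta^2aw^{p-2}|Dw|^2\,dx
-p\int aw^{p-1}Dw\cdot\big[(p-1)\eta^2b+2\eta D\eta\big]\,dx\\
-2p\int aw^p\,\eta\, D\eta\cdot b\,dx .
\end{multline*}
Note that $p(p-1)>0$ and $0<p/(p-1)\le2$. By Young's inequality, the sum of
the second and third terms is at most
\[
\frac{p(p-1)}2\int\eta^2aw^{p-2}|Dw|^2\,dx+C(1+p^2)G_p .
\]
It remains to use $w^{p-2}|Dw|^2=4p^{-2}|Dw^{p/2}|^2$.
\end{proof}

For $p\ge2$, the difficulty in \eqref{magic} is the term containing $m^\al$.
The next lemma controls it. Its starting point is the use of the embedding
$W^{1,1}\subset L^2$, familiar for the Keller--Segel system since \cite{JL}.
We apply it to a product, after truncating $m$ at a level that depends on the
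dissipation.

\begin{lem}\label{lem:key}
For each $\ep>0$ there is $C_\ep$ such that, for all $t$ and all
$f\in H^1(\Om)$,
\[
\int m^{1+\al}f^2\,dx\le\ep\int m|Df|^2\,dx
+C_\ep\big(1+I(t)\big)\int mf^2\,dx .
\]
\end{lem}
\begin{proof}
Let $A\ge4\bm^\al$, and define $\ell>0$ and $\zeta$ by
\[
\ell^\al=A\big(1+I(t)\big),\qquad
\zeta:=\big(m^{(1+\al)/2}-\ell^{(1+\al)/2}\big)_+ .
\]
If $m^{(1+\al)/2}\ge2\ell^{(1+\al)/2}$, then $m^{1+\al}\le4\zeta^2$.
Otherwise $m^\al\le4\ell^\al$. Therefore
\begin{equation}\label{split}
\int m^{1+\al}f^2\,dx\le4\ell^\al\int mf^2\,dx+4\|\zeta f\|_2^2 .
\end{equation}
On $\{m>\ell\}$ we have $m^{\al/2}\le2h$. By \eqref{basic},
\[
\int\frac{\zeta^2}{m}\,dx\le\int_{\{m>\ell\}}m^\al\,dx
\le\frac{16}{\ell^{\al}}\,\|h\|_4^4\le\frac CA .
\]
Moreover, $|D\zeta|\le\frac{1+\al}2m^{(\al-1)/2}|Dm|$, so that
$\int|D\zeta|^2/m\,dx\le CI$. The Cauchy--Schwarz inequality now gives
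\begin{gather*}
\|\zeta Df\|_1^2\le\frac CA\int m|Df|^2\,dx,\qquad
\|\zeta f\|_1^2\le\frac CA\int mf^2\,dx,\\
\|fD\zeta\|_1^2\le CI\int mf^2\,dx .
\end{gather*}
In two dimensions, $\|g\|_2\le C(\|Dg\|_1+\|g\|_1)$. We apply this to
$g=\zeta f$, insert the result in \eqref{split}, and take $A$ large in terms
of $\ep$.
\end{proof}

We also need a Nash inequality for the weight $a$. As in the theory of
non-uniformly elliptic equations \cite{Tr2}, integrability of $a$ and
$a^{-1}$ replaces pointwise bounds.

\begin{lem}\label{lem:nash}
Let $V\ge0$ satisfy $\|V\|_{L^4(Q)}\le L$ for every cell $Q$. There is
$C_L$ such that, for all $p\ne0$, all $\ep\in(0,1)$ and all $t$,
\begin{equation}\label{nash}
\int V\eta^2aw^p\,dx\le\ep(\cD_p+G_p)+C_L\,\ep^{-21}N_{p/2}^2 .
\end{equation}
\end{lem}
\begin{proof}
Let $g:=\eta w^{p/2}$. We first take all norms over one cell $Q$, and we
write $\|g\|_{1/2}:=(\int_Qg^{1/2})^2$. By Sobolev's inequality,
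$\|g\|_6\le C(\|Dg\|_{3/2}+\|g\|_{3/2})$. Interpolating $L^{3/2}$ between
$L^6$ and $L^{1/2}$, we may replace the last norm by $\|g\|_{1/2}$. Since
$\|g\|_4\le\|g\|_6^{21/22}\|g\|_{1/2}^{1/22}$, Young's inequality yields
\[
\|g\|_4^2\le\delta\|Dg\|_{3/2}^2+C\delta^{-21}\|g\|_{1/2}^2
\qquad\text{for }0<\delta<1 .
\]
H\"older's inequality and \eqref{cells} give
\begin{equation}\label{holder}
\begin{gathered}
\|Dg\|_{3/2}^2\le\|a^{-1}\|_3\int_Qa|Dg|^2\,dx\le C\int_Qa|Dg|^2\,dx,\\
\|g\|_{1/2}\le\|a^{-1}\|_1\int_Qag\,dx\le C\int_Qag\,dx,
\end{gathered}
\end{equation}
and $\int_QVag^2\le\|V\|_4\|a\|_4\|g\|_4^2\le CL\|g\|_4^2$. Summing over the
cells, we find
\[
\int Vag^2\,dx\le CL\delta\int a|Dg|^2\,dx
+CL\delta^{-21}\Big(\int ag\,dx\Big)^2 .
\]
Finally, $\int a|Dg|^2\le2(\cD_p+G_p)$ and $\int ag\le CN_{p/2}$. We take
$\delta$ to be a small multiple of $\ep$.
\end{proof}

\begin{prop}\label{prop:Lp}
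For every $r<\infty$ there is $C_r$ such that $\|m(t)\|_{L^r(Q)}\le C_r$ for
all $t$ and all cells $Q$.
\end{prop}
\begin{proof}
Fix $p=2^k$ with $k\ge1$, and let $f:=\eta w^{(p-1)/2}$. Then
$mf^2=\eta^2aw^p$ and $\int m|Df|^2\le2(\cD_p+G_p)$. We apply Lemma
\ref{lem:key} with $\ep=1/(4(p-1))$ to the right-hand side of \eqref{magic}.
Since $\kap\ge0$ and $2(p-1)/p\ge1$, we get
\[
G_p'+\tfrac12\cD_p\le C_p(1+I)G_p .
\]
By \eqref{nash} with $V=1$ and $\ep$ small,
$(C_p+1)G_p\le\frac12\cD_p+C_p'N_{p/2}^2$. Hence
\[
G_p'\le(C_pI-1)G_p+C_p'N_{p/2}^2 .
\]
Because $\int_0^TI\,dt\le E(0)$, Gronwall's lemma gives
\[
N_p\le e^{C_pE(0)}\Big(\sup_yG_p(0)+C_p'N_{p/2}^2\Big).
\]
Starting from $N_1\le C$, we obtain a bound for each $N_{2^k}$. To conclude,
note that
\[
\int_Qm^{p/2}\,dx\le\Big(\int_Qaw^p\,dx\Big)^{1/2}
\Big(\int_Qa^{p-1}\,dx\Big)^{1/2},
\]
and use \eqref{cells}.
\end{proof}

Next we let $p\to\pm\infty$, by means of the iteration of Moser and Alikakos
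\cite{Al}.

\begin{prop}\label{prop:bounds}
On $\Om\times[0,T)$ we have
\[
C^{-1}\le w\le C,\qquad |u|\le C,\qquad C^{-1}\le m\le C .
\]
\end{prop}
\begin{proof}
\emph{Step 1.} Let $p_0=1$ or $p_0<0$. We claim that a bound for $N_{p_0}$
gives a bound for $\sup w^{p_0}$. Let $p=2^kp_0$ with $k\ge1$, and let
$V:=1+m^\al$. By \eqref{magic} and $0\le\kap\le C$,
\[
G_p'+G_p+\cD_p\le C_0(1+p^2)\int V\eta^2aw^p\,dx .
\]
Proposition \ref{prop:Lp} allows us to use \eqref{nash} with this $V$. We
choose $\ep^{-1}=2C_0(1+p^2)$, where we may assume $C_0\ge1$. Then
\[
G_p'+\tfrac12G_p\le C(1+p^2)^{22}N_{p/2}^2 .
\]
With $B:=\sup w(\cdot,0)^{p_0}$ we have $G_p(0)\le CB^{2^k}$. Therefore
\[
N_p\le C\max\big\{B^{2^k},\,(1+p^2)^{22}N_{p/2}^2\big\}.
\]
The numbers $n_k:=\max\{B,(N_{2^kp_0})^{2^{-k}}\}$ thus satisfy
\[
n_k\le\big[C(1+4^kp_0^2)^{22}\big]^{2^{-k}}n_{k-1}.
\]
The product of these factors converges, so $(n_k)$ is bounded. Since
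$\sup w^{p_0}\le\liminf_kn_k$, the claim follows. The choice $p_0=1$ gives
$w\le C$.

\emph{Step 2.} We bound $N_{p_0}$ for some $p_0<0$. For $-1\le p<0$,
inequality \eqref{magic} gives
\begin{equation}\label{negative}
G_p'+\frac{2}{|p|}\cD_p\le C_1G_p,
\end{equation}
with $C_1$ independent of $p$. If $\Om=\R^2$, we take $p_0=-1$ and apply
Gronwall's lemma.

If $\Om\ne\R^2$, we need a bound that does not depend on $T$. Let
$\theta\in(0,1)$ and $S:=\{w(\cdot,t)\ge\theta\}$. By conservation of mass,
\[
\int m_0\,dx=\int aw\,dx\le\theta\|a\|_1+\|w\|_\infty\|a\|_2|S|^{1/2}.
\]
In view of \eqref{cells} and Step 1, we can fix $\theta$, independently of
$t$, so that $|S|\ge c$. The function $g:=w^{p/2}$ is at most
$\theta^{-1/2}$ on $S$. The Sobolev--Poincar\'e inequality therefore gives
$\|g\|_4\le C(\|Dg\|_{3/2}+1)$. Using the first line of \eqref{holder}, we
obtain
\[
G_p\le\|a\|_2\|g\|_4^2\le C_2(\cD_p+1),
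\]
with $C_2$ independent of $p\in[-1,0)$. Choose $p=p_0$ with
$2/|p_0|\ge C_2(C_1+1)$. Then \eqref{negative} becomes
$G_{p_0}'+G_{p_0}\le2/|p_0|$, and so $N_{p_0}\le C$. In both cases, Step 1
now gives $w\ge C^{-1}$.

\emph{Step 3.} We have $\kap\ge c$. This is clear if $\Om=\R^2$. Otherwise
$\kap\ge c\langle e^{-\al u}\rangle\ge c$, by Step 2 and Jensen's inequality.
By \eqref{eq:u},
\begin{equation}\label{ode}
(e^{\al u})_t=\al\big(w^\al-\kap e^{\al u}\big).
\end{equation}
Both $w$ and $\kap$ lie between positive constants, and hence so does
$e^{\al u}$. The bounds for $m=we^{-u}$ follow.
\end{proof}

\begin{prop}\label{prop:decay}
If $\Om\ne\R^2$ and $b=0$, then
\[
\|m(t)-\bm\|_2^2+\|u(t)\|_{H^1}^2\le Ce^{-ct},\qquad
\int_0^T\|Dw\|_2^2\,dt\le C .
\]
\end{prop}
\begin{proof}
By Proposition \ref{prop:bounds}, $E$ is comparable to
$\|m-\bm\|_2^2+\|u\|_{H^1}^2$, and $I$ is comparable to $\|Dm\|_2^2$. In
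particular, $\|m-\bm\|_2^2\le CI$. Let $J:=\int(m-\bm)u\,dx$, so that
$|J|\le CE$. Since $m-\bm$ has zero average,
\begin{align*}
J'&=-\int(Dm+mDu)\cdot Du\,dx+\int(m-\bm)(m^\al-\bm^\al)\,dx\\
&\le-c\|Du\|_2^2+CI .
\end{align*}
For small $\delta>0$, the function $E+\delta J$ is comparable to $E$ and
satisfies $(E+\delta J)'\le-c(E+\delta J)$. This proves the first estimate.
The second follows because $Dw=e^u(Dm+mDu)$, so that
$\|Dw\|_2^2\le C(I+E)$.
\end{proof}

The last estimate concerns first derivatives. Let
\[
X:=H^1(\Om)\cap W^{1,4}(\Om)\subset L^\infty(\Om).
\]
We denote by $P_s$ the heat semigroup of $\Om$, with the Neumann condition if
there is a boundary. We use two standard facts (see \cite{He} and
\cite[Lemma 1.3]{Wi}). For $2\le r<\infty$, the semigroup is strongly
continuous on $W^{1,r}(\Om)$, and
\begin{equation}\label{heat}
\|P_sg\|_{W^{1,r}}\le C_r\,s^{-1+1/r}\|g\|_2\qquad\text{for }0<s\le1 .
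\end{equation}
In particular, $\|P_sg\|_X\le Cs^{-3/4}\|g\|_2$.

\begin{prop}\label{prop:gradient}
For each $\tau\in(0,1]$ there is a constant $C_{\tau,T}$ such that
\[
\|u(t)\|_X+\|w(t)-\bm\|_X\le C_{\tau,T}\qquad\text{for }\tau\le t<T .
\]
If $\Om\ne\R^2$ and $b=0$, this constant does not depend on $T$.
\end{prop}
\begin{proof}
Propositions \ref{prop:energy} and \ref{prop:bounds} give
\begin{gather*}
\|w-\bm\|_2+\|u_t\|_2+\|u_t\|_\infty\le C,\\
\|Dw\|_2^2\le C(1+I),\qquad \|R\|_2\le C(1+\|Dw\|_2).
\end{gather*}
By maximal $L^2$ regularity for \eqref{eq:w}, the functions $w_t$ and $D^2w$
are square integrable on $\Om\times(0,T')$ for $T'<T$. We may therefore
multiply \eqref{eq:w} by $aw_t$. With $Y:=\int a|Dw|^2\,dx$, we get
\[
\frac12Y'+\int aw_t^2\,dx=\frac12\int a_t|Dw|^2\,dx+\int aRw_t\,dx .
\]
Hence $Y'+Y+\int aw_t^2\,dx\le C(1+I)$, and so
\begin{equation}\label{H1}
\|Dw(t)\|_2+\|R(t)\|_2+\int_t^{\min\{t+1,T\}}\|w_t\|_2^2\,ds\le C .
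\end{equation}

Next, $\|Dw\|_{H^1}\le C(\|\Del w\|_2+\|Dw\|_2)$ by elliptic regularity.
Combining this with \eqref{lady}, \eqref{eq:w} and \eqref{H1}, we find
\[
\|Dw\|_4^2\le C\|Dw\|_2\big(1+\|w_t\|_2+\|Du\|_4\|Dw\|_4\big).
\]
Consequently,
\begin{equation}\label{Dw4}
\|Dw\|_4\le C(1+\|w_t\|_2)+C\|Dw\|_2\|Du\|_4 .
\end{equation}
Differentiating \eqref{eq:u} gives
\[
(Du)_t+\al m^\al Du=\al m^\al\,\frac{Dw}{w}.
\]
Since $\al m^\al\ge c_0$ for some constant $c_0>0$, it follows that
\[
\|Du(t)\|_4\le Z(t):=e^{-c_0t}\|Du_0\|_4
+C\int_0^te^{-c_0(t-s)}\|Dw(s)\|_4\,ds .
\]
By \eqref{Dw4} and Young's inequality,
\[
Z'\le\Big(C\|Dw\|_2^2-\frac{c_0}2\Big)Z+C(1+\|w_t\|_2).
\]
Together with \eqref{H1}, this bounds $Z$, and hence $\|u\|_X$, on $[0,T)$.
If $\Om\ne\R^2$ and $b=0$, the bound does not depend on $T$, by Proposition
\ref{prop:decay}.

Finally, let $t_0\ge0$ and $\phi(s):=\|w(t_0+s)-\bm\|_X$. Duhamel's formula
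for \eqref{eq:w}, together with \eqref{heat} and the bound for $\|Du\|_4$,
gives
\[
\phi(s)\le Cs^{-3/4}+C\int_0^s(s-\sigma)^{-3/4}\big(1+\phi(\sigma)\big)\,d\sigma
\]
for $0<s\le1$ with $t_0+s<T$. The singular Gronwall lemma
\cite[Section 7.1]{He} yields $\phi(s)\le Cs^{-3/4}$. We take $s=\tau$ and
$t_0=t-\tau$.
\end{proof}

\begin{rem}\label{rem:3d}
Proposition \ref{prop:magic} holds in any dimension. The other estimates use
two-dimensional inequalities: the embedding $W^{1,1}\subset L^2$,
Trudinger's inequality and \eqref{lady}. In three dimensions the energy is
supercritical, and our argument does not decide whether large solutions stay
smooth.
\end{rem}

\section{Existence by Continuation in Time}\label{sec:exist}

In this section we subtract $\bm^\al t$ from $u$ for every choice of $\Om$,
and we again write $w=me^u$. The problem becomes
\begin{equation}\label{system}
w_t-\Del w=\cN(w,u),\qquad u_t=\cM(w,u),
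\end{equation}
with $Dw\cdot\nu=0$ on $\partial\Om$ and initial data
$(w_0,u_0)=(m_0e^{u_0},u_0)$. Here
\begin{align*}
\cM(w,u)&:=w^\al e^{-\al u}-\bm^\al,\\
\cN(w,u)&:=-Du\cdot Dw+\Div(wb)-w\,b\cdot Du+w\,\cM(w,u).
\end{align*}
A \emph{mild solution} is a pair such that $w-\bm$ and $u$ are continuous in
time with values in $X$, $\inf w(\cdot,t)>0$, and
\begin{equation}\label{mild}
w(t)=P_tw_0+\int_0^tP_{t-s}\,\cN(w,u)\,ds,\qquad
u(t)=u_0+\int_0^t\cM(w,u)\,ds .
\end{equation}

\begin{lem}\label{lem:local}
Let $\|w_0-\bm\|_X+\|u_0\|_X\le L$ and $w_0\ge1/L$. Then there is a unique
mild solution on an interval $[0,t_L]$, where $t_L\in(0,1]$ depends only on
$L$, $\al$, $\bm$, $b$ and $\Om$.
\end{lem}
\begin{proof}
Consider a set of pairs on which $(w-\bm,u)$ is bounded in $X\times X$ and
$w\ge1/(2L)$. Since $X\subset L^\infty$ and $\cM(\bm,0)=0$, the map $\cM$ is
bounded and Lipschitz from this set into $X$. Since
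$\|Du\cdot Dw\|_2\le\|Du\|_4\|Dw\|_4$, the map $\cN$ is bounded and Lipschitz
from it into $L^2$.

By the maximum principle, $P_tw_0\ge1/L$. Thus, for small
$\delta=\delta(L)$, all continuous pairs with
\[
\|w(t)-P_tw_0\|_X+\|u(t)-u_0\|_X\le\delta\qquad\text{on }[0,t_L]
\]
take values in a set of the above kind. By \eqref{heat}, the two integrals in
\eqref{mild} have size and Lipschitz constant at most $C(L)\,t_L^{1/4}$ in
$C([0,t_L];X)$. For small $t_L$, the contraction principle gives existence.
The same Lipschitz estimate gives uniqueness.
\end{proof}

\begin{lem}\label{lem:regular}
Under {\rm(A1)--(A3)}, a mild solution on $[0,T']$ gives a classical solution
of \eqref{eq-1}-\eqref{eq-2} on this interval.
\end{lem}
\begin{proof}
Integrating \eqref{ode} with $\kap=\bm^\al$, we have
\begin{equation}\label{formula}
e^{\al u(t)}=e^{\al u_0-\al\bm^\al t}
+\al\int_0^te^{-\al\bm^\al(t-s)}w(s)^\al\,ds .
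\end{equation}
Thus $u$ inherits the spatial regularity of $w$.

Since $\cN(w,u)\in L^\infty(0,T';L^2)$, estimate \eqref{heat} shows that
$Dw\in L^\infty(0,T';L^r)$ for all $r\in[2,\infty)$. By \eqref{formula}, the
same holds for $Du$. Hence $\cN(w,u)\in L^\infty(0,T';L^r)$ for these $r$.
By (A3), $Dw_0\cdot\nu=0$ on $\partial\Om$. The $L^r$ theory for the heat
equation \cite[Chapter IV]{LSU} then gives
$w-\bm\in W^{2,1}_r(\Om\times(0,T'))$. Taking $r$ large, we see that $w$ and
$Dw$ belong to $C^{\gam,\gam/2}$ for every $\gam\in(0,1)$. By
\eqref{formula}, so do $u$ and $Du$, and therefore $\cN(w,u)$. The Schauder
estimates \cite[Chapter IV]{LSU} yield
$w\in C^{2+\gam,1+\gam/2}(\overline\Om\times[0,T'])$. One more use of
\eqref{formula} gives the same regularity for $u$, and hence for
$m=we^{-u}$.
\end{proof}

We can now prove the main theorem.

\begin{proof}[Proof of Theorem {\rm\ref{thm:main}}]
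By Lemma \ref{lem:local}, there is a mild solution on a maximal interval
$[0,T)$. By Lemma \ref{lem:regular}, it is classical.

Suppose that $T<\infty$. The normalizations of $u$ in this section and in
Section \ref{sec:ape} differ by a function of $t$. This function is bounded
on $[0,T)$, because $0\le\kap\le C$. Propositions \ref{prop:bounds} and
\ref{prop:gradient} therefore provide a number $L$ such that
\[
\|w(t)-\bm\|_X+\|u(t)\|_X\le L,\qquad w(\cdot,t)\ge1/L,
\qquad\text{for }T/2\le t<T .
\]
We apply Lemma \ref{lem:local} at such a time $t$ with $t>T-t_L$. This
extends the solution beyond $T$, which is a contradiction. Hence $T=\infty$.
Uniqueness is Proposition \ref{prop:unique} below.

If $\Om\ne\R^2$, the constants in Proposition \ref{prop:bounds} do not depend
on $T$, so $C^{-1}\le m\le C$ for all times. Suppose also that $b=0$. By
Proposition \ref{prop:gradient}, the functions $m$ and $u-\langle u\rangle$
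are bounded in $W^{1,4}(\Om)$ for $t\ge1$. Estimate \eqref{decay} now follows
from Proposition \ref{prop:decay} and the Gagliardo--Nirenberg inequality
$\|g\|_\infty\le C\|g\|_2^{1/3}\|g\|_{W^{1,4}}^{2/3}$.
\end{proof}

\begin{rem}\label{rem:vacuum}
For $\al=1$, global existence also holds if we only assume $m_0\ge0$, and
$\bm\ge0$ when $\Om=\R^2$. Of course, the condition $\inf m>0$ is then
replaced by $m\ge0$. The proof changes as follows.

The maps $\cM$ and $\cN$ are now locally Lipschitz without any lower bound on
$w$, and $w\ge0$ by the maximum principle. In the energy estimate we use
\begin{gather*}
\Psi(s)=\int_{\bm}^s\frac{s-\sigma}{1+\sigma}\,d\sigma,\qquad
I=\int\frac{|Dm|^2}{1+m}\,dx,\\
h=\sqrt{1+m}-\sqrt{1+\bm}.
\end{gather*}
Then
\[
E'=-I+\int\frac{Dm\cdot q}{1+m}\,dx\le-\frac12I+E,
\]
which gives \eqref{basic}, \eqref{cells} and $\int_0^TI\,dt\le C$ on bounded
time intervals. Lemma \ref{lem:key} holds with $A\ge4(1+\bm)$, since it only
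involves $Dm$ on $\{m>\ell\}$. The proof of $w\le C$ uses only $p\ge2$ and is
unchanged. As $u_t\ge-\kap$, we obtain in turn $u\ge-C$, $m\le C$ and
$u\le C$. Finally, since $(Du)_t+mDu=aDw$, the proof of Proposition
\ref{prop:gradient} applies on bounded intervals with $c_0=0$.
\end{rem}

\appendix
\section{Uniqueness}\label{sec:unique}

Uniqueness of smooth solutions follows from a standard energy argument, which
we include for the convenience of the reader.

\begin{prop}\label{prop:unique}
Two classical solutions of \eqref{eq-1}-\eqref{eq-2} with the same data
coincide.
\end{prop}
\begin{proof}
Let $(u,m)$ and $(\tilde u,\tilde m)$ be classical solutions on $[0,T']$. Put
$\rho:=m-\tilde m$ and $\xi:=D(u-\tilde u)$. Subtracting the two equations
for the densities and multiplying by $\rho$, we get
\[
\frac12\frac{d}{dt}\|\rho\|_2^2+\|D\rho\|_2^2
=-\int\big(\rho\,(Du+b)+\tilde m\,\xi\big)\cdot D\rho\,dx .
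\]
Both densities lie between positive constants and have bounded gradients.
Hence
\[
|\xi_t|=|D(m^\al-\tilde m^\al)|\le C(|D\rho|+|\rho|).
\]
By Young's inequality,
\[
\frac{d}{dt}\big(\|\rho\|_2^2+\|\xi\|_2^2\big)
\le C\big(\|\rho\|_2^2+\|\xi\|_2^2\big).
\]
Gronwall's lemma gives $m=\tilde m$, and then $u=\tilde u$ by \eqref{eq-1}.
\end{proof}

\end{document}
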